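# Markov Convexity and Lipschitz Subquotients of Carnot Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a geodesic metric space is a Lipschitz quotient of a subset of a Carnot group if and only if it is doubling and Markov convex. Necessity comes from work of Mendel–Naor, Li and Gartland. For sufficiency, we show that every doubling, Markov $p$-convex geodesic space is a Lipschitz subquotient of a finite power of the jet space $J^{r-1}(\mathbb R)$ whenever $2r>p+1$. This determines the least possible step to within one. As corollaries, every doubling subset of Hilbert space is a Lipschitz subquotient of a power of the Heisenberg group, and every Carnot group is a Lipschitz subquotient of a metabelian one.

## 1. Introduction

### 1.1. Background

The Ribe program seeks metric formulations of local properties of Banach spaces. For uniform convexity of power type, the relevant invariant was introduced by Lee, Naor and Peres [LNP].

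**Definition 1.1** ([LNP], [MN]). Given a Markov chain $(X_t)_{t\in\mathbb Z}$, let $\tilde X_t(s)$ be a copy that coincides with it until time $s$ and then evolves independently. A metric space $M$ is *Markov $p$-convex* if there is $\Pi<\infty$ such that, for every chain and every map $f$ from its state space to $M$,
$$\sum_{k\ge0}\sum_{t\in\mathbb Z}2^{-kp}\,\mathbb E\,d\big(f(X_t),f(\tilde X_t(t-2^k))\big)^p\le\Pi^p\sum_{t\in\mathbb Z}\mathbb E\,d\big(f(X_{t+1}),f(X_t)\big)^p .$$
The least such $\Pi$ is $\Pi_p(M)$. We call $M$ *Markov convex* if this holds for some $p\in[2,\infty)$.

**Definition 1.2.** A surjection $f:Z\to X$ is a *Lipschitz quotient map* with constant $L$ if the following holds after rescaling the metric of $Z$: the map $f$ is 1-Lipschitz, and for all $z\in Z$ and $x\in X$ some $z'\in f^{-1}(x)$ has $d(z,z')\le L\,d(f(z),x)$. If $Z\subseteq Y$, then $X$ is a *Lipschitz subquotient* of $Y$.

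**Theorem 1.3** (Theorem 1.3 and Proposition 4.1, [MN]). *For $p\geq 2$, a Banach space is Markov $p$-convex exactly when it has an equivalent norm with modulus of convexity of power type $p$. If $X$ is a Lipschitz subquotient of $Y$ with constant $L$, then $\Pi_p(X)\le L\,\Pi_p(Y)$.*

Li proved that Carnot groups are Markov convex [Li1] and found the exponent 4 for the Heisenberg group [Li2]. Gartland obtained the following bound and proved it sharp for the jet spaces $J^{r-1}(\mathbb R)$.

**Theorem 1.4** ([G]). *A Carnot group of step $r$ is Markov $2r$-convex.*

A Lipschitz subquotient of a Carnot group is therefore Markov convex. It is also *doubling*: each ball is covered by boundedly many balls of half the radius. Gartland used Markov convexity to rule out subquotient maps between certain Carnot groups. It is natural to ask which other obstructions exist. For biLipschitz embeddings between Carnot groups, Pansu's theorem [P] supplies many algebraic ones.

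The closest earlier positive results concern snowflakes and trees. Assouad [A] embedded every doubling space into some $\mathbb R^N$ after raising its metric to a power less than one. Doubling trees embed into $\mathbb R^N$ without this change [GKL], and the Euclidean distortion of a geodesic tree is comparable to its Markov 2-convexity constant [LNP]. On the other hand, a recent preprint [O] constructs a doubling subset of Hilbert space with no biLipschitz embedding into any $\mathbb R^N$, answering the Lang–Plaut problem.

### 1.2. Summary of Results

Our main result shows that, for geodesic spaces, there are no other obstructions.

**Theorem 6.4.** *Let $p\ge2$, and let $X$ be a doubling metric space that is a Lipschitz subquotient of a Markov $p$-convex geodesic space $Y$. For each integer $r$ with $2r>p+1$, there is $m$ such that $X$ is a Lipschitz subquotient of $J^{r-1}(\mathbb R)^m$.*

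The number $m$ and the resulting constant depend only on $p$, $r$, $\Pi_p(Y)$, the doubling constant of $X$, and the given subquotient constant. We call these the *data*. The theorem is proved at the end of Section 6.

**Corollary 1.5.** *A geodesic space is a Lipschitz subquotient of a Carnot group if and only if it is doubling and Markov convex. An arbitrary metric space is a Lipschitz subquotient of a Carnot group if and only if it is doubling and is a Lipschitz subquotient of some Markov convex geodesic space.*

*Proof.* Doubling passes to subsets and Lipschitz quotients. Apply Theorems 1.3, 1.4 and 6.4. ∎

**Corollary 1.6.** *Let $X$ be doubling, geodesic and Markov convex. Let $p(X)$ be the infimum of the $p\ge2$ for which $X$ is Markov $p$-convex, and let $s(X)$ be the least step of a Carnot group having $X$ as a Lipschitz subquotient. Then*
$$p(X)\le 2s(X)\le p(X)+3 .$$

*Proof.* Theorems 1.3 and 1.4 give the first inequality. For the second, take the least $r$ with $2r>p(X)+1$ in Theorem 6.4. ∎

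Since $Y$ need not be doubling, the theorem is also a form of dimension reduction.

**Corollary 1.7.** *Every doubling subset of a superreflexive Banach space is a Lipschitz subquotient of a Carnot group. For Hilbert space, and for $L^p$ with $1<p<3$, the group can be a finite power of the Heisenberg group.*

*Proof.* Superreflexive spaces are Markov convex by Pisier's renorming theorem [Pi] and Theorem 1.3. The space $L^p$ is Markov $\max(2,p)$-convex, and $J^1(\mathbb R)$ is the Heisenberg group. ∎

**Corollary 1.8.** *Every Carnot group of step $s$ is a Lipschitz subquotient of a finite power of $J^s(\mathbb R)$.*

*Proof.* Take $p=2s$ and $r=s+1$. ∎

Powers of $J^s(\mathbb R)$ are metabelian, as are all their graded subquotient groups. The free Carnot group of step 4 on three generators is not. Thus a Lipschitz subquotient relation between Carnot groups does not imply an algebraic one.

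Our argument does not reach the endpoint $2r=p$. In particular, it leaves the following open.

**Question 1.9.** Is every doubling subset of Hilbert space a Lipschitz subquotient of some $\mathbb R^N$?

## 2. Discussion of Proof Methods

We first reduce to a finite graph $W$. We then assign to each walk in $W$ a Lipschitz path in a Carnot group, using only the past of the walk, so that nearby points in the group come from nearby vertices. The union of these paths is the required subset.

Section 4 contains the main use of Markov convexity. By duality, the future of any walk can be predicted at every scale with bounded total error. The predictions can moreover be chosen from lists of polynomial size. The potential function used for this is modeled on the renorming arguments of [Pi] and [MN].

Section 5 records the predictions in a function $F=\sum_j\delta_j^rS_j(\theta_j)$ and lifts the walk to the jet of $F$. As in Assouad's construction, each scale $\delta_j$ holds boundedly many symbols. They change as a clock $\theta_j$ advances, and the clock runs slowly when predictions are good. The difficulty is that a partly completed change at a coarse scale obscures the finer symbols. To prevent this, each scale also describes the clock above it.

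These lifts have bounded average speed, while a Lipschitz quotient requires bounded speed at every step. Section 6 runs the construction on many intervals and gives shorter intervals priority. A stopping time argument of the kind used in corona decompositions [DS] bounds the total work.

## 3. Preliminaries

Constants in $\lesssim$ and $O(\cdot)$ depend only on the data. Products carry the sum of the metrics. We often use greedy coloring: in a doubling space, a $\delta$-separated set can be colored with $O(A^{O(1)})$ colors so that distinct points within distance $A\delta$ have different colors.

### 3.1. Jet Spaces

The jet space $J^{r-1}(\mathbb R,\mathbb R^N)$ is a Carnot group of step $r$ with coordinates $x\in\mathbb R$ and $u_0,\dots,u_{r-1}\in\mathbb R^N$; see [W], [RW]. Horizontal curves satisfy $u_k'=u_{k+1}x'$ for $k<r-1$ and have speed $|(x',u_{r-1}')|$. We omit $\mathbb R^N$ when $N=1$.

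This group is a graded subgroup of $J^{r-1}(\mathbb R)^N$, and so is $\mathbb R^N$. Inclusions of graded subgroups are biLipschitz, because any two homogeneous norms are equivalent.

The jet $jF(t)=(t,F(t),\dots,F^{(r-1)}(t))$ of a smooth function is horizontal, with speed at most $1+|F^{(r)}|$.

**Lemma 3.1.** *If $\varrho=d(jF(t),j\tilde F(s))$, then*
$$|t-s|\le\varrho,\qquad|F^{(r-1)}(t)-\tilde F^{(r-1)}(s)|\le\varrho,\qquad\Big|F(t)-\sum_{k<r}\tilde F^{(k)}(s)\frac{(t-s)^k}{k!}\Big|\le\varrho^r .$$

*Proof.* The first two bounds follow from the formula for speed. Along a geodesic between the two jets we have $|t-x|\le\varrho$, and $\sum_{k<r}u_k(t-x)^k/k!$ has derivative $u_{r-1}'(t-x)^{r-1}/(r-1)!$. Integrating gives the third. ∎

### 3.2. Reduction to Graphs

The graph below is a weighted hyperbolic filling; compare [BP].

**Lemma 3.2.** *Let $X$ be as in Theorem 6.4, finite, with distinct points at distance at least 1. Then $X$ lies in the vertex set of a finite connected graph $W$ with unit edges, with $d_X\lesssim d_W\lesssim d_X$ on $X$. The doubling constant of $W$ and $\Pi_p(W)$ are bounded in terms of the data.*

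*Proof.* Choose $2^{k_0}\ge\operatorname{diam}X$ and maximal $2^k$-separated sets $X_k$ for $0\le k\le k_0$. Call the pairs $(x,k)$ with $x\in X_k$ *nodes*. Join distinct nodes $(x,k)$ and $(x',k')$ by a path of $2^k$ edges, called a *link*, if $k\le k'\le k+1$ and $d(x,x')\le2^{k+3}$. For $w$ interior to this link, or $w=(x,k)$, put $x(w)=x$ and $h(w)=2^k$. Writing $h=h(w)$ and $h'=h(w')$, we have
$$d_X(x(w),x(w'))\lesssim d_W(w,w')+h+h',\qquad d_W(w,w')\lesssim d_X(x(w),x(w'))+h+h'.\tag{3.1}$$
The first bound follows from the lengths of the links. For the second, ascend from both points until the two nodes reached are equal or linked. Identify $X$ with $X\times\{0\}$.

A ball $B(w,\rho)$ with $h(w)\gg\rho$ meets boundedly many links. Otherwise $h\lesssim\rho$ throughout the ball. For a small constant $c$, the ball then meets boundedly many links with $h\ge c\rho$, and by (3.1) its remaining points are covered by boundedly many balls of radius $\rho/2$. So $W$ is doubling.

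Let $f:Z\to X$, with $Z\subseteq Y$, be as in Definition 1.2. The *lifts* of a node $(x,k)$ are the points of $f^{-1}(x)$. The lifts of an interior vertex of the above link are the corresponding points of all geodesics of length at most $2^{k+3}L$ from $f^{-1}(x)$ to $f^{-1}(x')$. Every lift of a vertex is within $8L$ of a lift of each neighbor. By (3.1), lifts $y,y'$ of $w,w'$ satisfy
$$d_W(w,w')\le A\,d_Y(y,y')+A(h+h')$$
for a constant $A$.

Color the nodes with boundedly many colors, so that distinct nodes with $|k-k'|\le10$ and $d(x,x')\le A'2^{k}$ have different colors. Put $\psi(x,k)=2^ke_{\mathrm{color}(x,k)}\in\ell_1^N$, and extend affinely along links. Then $\psi$ is 3-Lipschitz and $h(w)\le|\psi(w)|\le2h(w)$.

If $A'$ is large and $d_W(w,w')\le2A(h+h')$, then $|\psi(w)-\psi(w')|\gtrsim d_W(w,w')$. Indeed, either $h$ and $h'$ differ by a factor of at least 4, or the distinct endpoints of links containing $w$ and $w'$ have distinct colors. Hence $(y,\psi(w))\mapsto w$, with $y$ a lift of $w$, is a Lipschitz quotient map from a subset of $Y\times\ell_1^N$. Apply Theorem 1.3. ∎

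### 3.3. Walks

Fix such a graph $W$ until the proof of Theorem 6.4. A *walk* is a map $\gamma:\mathbb Z\to W$ with steps of length at most 1. For real $t$ put $\gamma(t)=\gamma(\lfloor t\rfloor)$. An object attached to $\gamma$ is *known at time $t$* if it depends only on $\gamma|_{(-\infty,t]}$.

Dyadic intervals are written $I=[t_I,t_I+|I|)$ and have length at least 1. Put $I^*=[t_I,t_I+4|I|)$. For a power of two $L\ge 1$, let $I(L,t)$ be the dyadic interval of length $L$ with $L\le t-t_I<2L$. In Sections 4 and 5, $T$ is a power of two and $\mathcal D$ is the set of dyadic subintervals of $[0,T)$.

## 4. Predicting Walks

The goal of this section is Proposition 4.4, which gives accurate predictions with short names.

**Lemma 4.1.** *Let $\gamma:\{0,\dots,4T\}\to W$ be random, with steps of length at most 3. Let $\gamma^s$ be a conditionally independent copy given the history up to time $s$. Then*
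$$\sum_{I\in\mathcal D}|I|^{-p}\,\mathbb E\max_{I^*}d(\gamma,\gamma^{t_I})^{p+1}\lesssim T .$$

*Proof.* Extend $\gamma$ constantly in both directions and put $\Delta(s,t)=\mathbb E\,d(\gamma(t),\gamma^s(t))^p$. The time and history form a Markov chain, so $\sum_{k,t}2^{-kp}\Delta(t-2^k,t)\lesssim T$.

If $s'\le s$, comparing both $\gamma$ and $\gamma^s$ with a further copy that branches at $s'$ gives $\Delta(s,t)\le2^p\Delta(s',t)$. Taking $s=t_I$ and $s'=t-4|I|$, we get
$$\sum_{I}|I|^{-p}\sum_{t\in I^*\cap\mathbb Z}\Delta(t_I,t)\lesssim T.$$
Finally, $d(\gamma,\gamma^{t_I})$ vanishes at $t_I$ and changes by at most 6 per step. If its maximum on $I^*$ is $M$, it is at least $M/2$ at no fewer than $M/12$ integers of $I^*$. ∎

Regard $W$ as a subset of $\ell_\infty(W)$, isometrically.

**Lemma 4.2.** *To each walk and each $I\in\mathcal D$ one can assign $g_I:I^*\to\ell_\infty(W)$, known at time $t_I$ and with values within $4|I|$ of $\gamma(t_I)$, so that $e_I=\sup_{I^*}\|g_I-\gamma\|$ satisfies*
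$$\sum_{I\in\mathcal D}|I|(e_I/|I|)^{p+1}\lesssim T.$$

*Proof.* Only integer times matter, and there are finitely many walks on $[0,4T]$. The permitted assignments form a compact convex set. For each walk, the sum is a continuous convex function on this set.

For any probability measure on walks, take $g_I$ to be the conditional expectation of $\gamma$ given the history up to $t_I$. The expected sum is $O(T)$ by Jensen's inequality and Lemma 4.1. The minimax theorem gives one assignment that works for all walks. ∎

**Lemma 4.3.** *For dyadic $I\subseteq[0,4T)$ and $i\ge1$, there are sets $\mathcal C(I,i)$ of walks on $I$ with the following properties.*

1. *For $A\ge 1$, at most $O_A(2^{O(i)})$ members start in any ball of radius $A|I|$.*
2. *For every walk $\gamma$, there are numbers $\alpha_I\le2|I|$ such that $\gamma|_I$ is within uniform distance $2^{-i}|I|+\alpha_I$ of $\mathcal C(I,i)$ for all $i$. For each $q>p+1$, they satisfy $\sum_I|I|(\alpha_I/|I|)^q\lesssim_qT$.*

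*Proof.* Let $J$ be dyadic, and let $\mu$ be a law on sequences indexed by $\bar J\cap\mathbb Z$ with steps at most 3. For dyadic $I\subseteq J$ put
$$\ell_I(\mu)=\min_g|I|^{-p}\,\mathbb E_\mu\max_{\bar I}d(\gamma,g)^{p+1},$$
where the $W$-valued sequence $g$ is a function of the history up to $t_I$. This is concave in $\mu$. For $d(x,y)\le3|J|$, let $V_J(x,y)$ be the maximum of $\sum_{I\subseteq J}\ell_I(\mu)$ over laws on sequences from $x$ to $y$. By Lemma 4.1, $0\le V_J\lesssim|J|$.

For a walk $\gamma$, write $V_J(\gamma)$ for the value at its endpoints on $\bar J$. Concatenating independent optimal sequences shows that $V_J(\gamma)$ is superadditive under dyadic subdivision.

Let $\mathcal C(I,0)$ consist of the constant walks at a maximal $|I|$-separated set. Fix $i\ge1$, and let $m\lesssim i$ be least with $2^{-m}\le c2^{-i(p+1)}$, where $c$ is a small constant. If $|I|<2^m$, put $\mathcal C(I,i)=\mathcal C(I,i-1)$.

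Otherwise, divide $I$ into intervals $I_l$ of length $h=2^{-m}|I|$, and divide $W$ into the Voronoi cells of a maximal $h/2$-separated set. For each ordered pair of cells joined by a walk on $\bar I$, choose such a walk $\omega$ maximizing $\sum_lV_{I_l}(\omega)$. Add these walks to $\mathcal C(I,i-1)$ to form $\mathcal C(I,i)$. Doubling gives (1).

Call $I$ *$i$-bad* if $\gamma|_I$ is farther than $2^{-i}|I|$ from $\mathcal C(I,i)$. Suppose $I$ is $i$-bad and $|I|\ge2^m$. Let $\omega$ be the walk chosen for the cells of the endpoints of $\gamma$.

Let $\mu_1$ concatenate independent optimal sequences between the successive subdivision points of $\gamma$. Define $\mu_2$ in the same way from $\omega$, after replacing its two endpoints by those of $\gamma$. This is possible because steps of length 3 are allowed, and it changes $\sum_lV_{I_l}(\omega)$ by $O(h)$.

Sequences drawn from $\mu_1$ stay within $4h$ of $\gamma$, and those from $\mu_2$ stay within $5h$ of $\omega$. So each of the former is at uniform distance at least $2^{-i-1}|I|$ from each of the latter. All have the same starting point. Hence $\ell_I((\mu_1+\mu_2)/2)\gtrsim2^{-i(p+1)}|I|$. For small $c$, concavity and the choice of $\omega$ give
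$$V_I(\gamma)-\sum_lV_{I_l}(\gamma)\gtrsim2^{-i(p+1)}|I| .$$

The left side is always nonnegative, and its sum over all $I$ with $|I|\ge2^m$ telescopes to $O(mT)$. The shorter intervals also have total length $O(mT)$. So the $i$-bad intervals have total length $O(i2^{i(p+1)}T)$.

Put $\alpha_I=2^{2-i}|I|$ for the least $i$ such that $I$ is $i$-bad, and $\alpha_I=0$ if there is none. This gives (2). ∎

**Proposition 4.4.** *Let $q>p+1$ and $A\ge1$. To each walk, each $I\in\mathcal D$ and each $i\ge1$, one can assign a number $\rho_I\ge0$, a map $c_{I,i}:I^*\to W$, and a binary name for $c_{I,i}$ of length $O_A(i)$. All are known at time $t_I$, and the following hold.*

1. *We have $\rho_I\lesssim|I|$ and $\sum_I|I|(\rho_I/|I|)^q\lesssim_qT$.*
2. *If $t\in I^*$ and $t_I+|I|\le t\le T$, then, summing over powers of two,*
$$d(\gamma(t),c_{I,i}(t))\lesssim1+2^{-i}|I|+\sum_{L<|I|}\rho_{I(L,t)} .$$
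3. *If two walks are within $A|I|$ at some time of $I^*$ and give the same name, they give the same $c_{I,i}$.*

*Only the names depend on $A$.*

*Proof.* On each of the four dyadic intervals $J$ of length $|I|$ in $I^*$, let $c_{I,i}$ be a member of $\mathcal C(J,i)$ nearest to $g_I$. It stays within $O(|I|)$ of $\gamma(t_I)$. Color $\mathcal C(J,i)$ so that distinct members starting within a large multiple of $A|I|$ have different colors. The name lists the four colors. This gives (3).

Put
$$\xi_I=\sup_i\Big(\sup_{I^*}\|g_I-c_{I,i}\|-2^{-i}|I|\Big)_+\le e_I+\max_J\alpha_J,\qquad\rho_I=\max_{I'}\Big(\xi_{I'}+\sup_{I^*\cap I'^*}\|g_I-g_{I'}\|\Big).$$
Here $I'\in\mathcal D$ ranges over intervals of length $2|I|$ with $t_{I'}\le t_I$ and $I'^*\cap I^*\neq\emptyset$. An empty maximum is zero.

Lemmas 4.2 and 4.3 give (1). For (2), pass from $c_{I,i}$ through $g_I,g_{I(|I|/2,t)},\dots,g_{I(1,t)}$ to $\gamma(t)$ by the triangle inequality. When $|I|=1$, (2) is immediate. ∎

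## 5. Lifting Walks with Bounded Average Speed

We now construct the lifts described in Proposition 5.10. Choose $\eta\in(0,1/10)$ with $q:=2r(1-\eta)^2>p+1$. Let $\Lambda$ be a large power of two, and put
$$R=2r+3,\qquad\kappa=\frac{\eta}{16R},\qquad\varepsilon=\Lambda^{-R},\qquad\sigma_0=\Lambda^{-2/\kappa},\qquad\delta_j=\Lambda^j .$$
In this section $C$ denotes constants depending only on $r$ and $\eta$, and $\Lambda$ is large in terms of them. In particular, $C\varepsilon\le\Lambda^{-2r-2}$. Constants in $\lesssim$ may depend on $\Lambda$.

We apply Proposition 4.4 with a constant $A$ to be chosen at the end. The *levels* are $0,\dots,n$, where $\delta_n\le\sigma_0T<\delta_{n+1}$. Assume $T$ is large.

### 5.1. Clocks and Records

**Definition 5.1.** The *events* are the intervals $I\in\mathcal D$, with $\sigma_I=\min\{\sigma_0,(\rho_I/|I|)^{1-\eta}\}$, and the interval $[-T,0)$, with $\sigma_I=\sigma_0$. For $t>t_I$ put
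$$s_I(t)=t-t_I,\qquad a_I(t)=\sigma_I\min\{s_I(t),|I|\}.$$
An event is *present* at level $j\ge1$ when $a_I\ge\delta_j$. Then $s_I/\delta_j\ge1/\sigma_0$, and we set
$$\nu_{j,I}=\min\{(a_I/\delta_j)^R,\ (s_I/\delta_j)^\eta\}\ge1,\qquad\lambda_{j,I}=\nu_{j,I}/s_I .$$
Otherwise both are zero. On $[0,T]$, define the *rates* $\lambda_j=\max_I\lambda_{j,I}$ for $j\ge1$ and $\lambda_0=\Lambda^R$. The *clocks* are $\tau_j(t)=\int_0^t\lambda_j$.

A *record* of level $j$ is a pair $h=(j,m)$, with $m\in\mathbb Z$, whose *life*
$$P(h)=\{t\in[0,T]:|\tau_j(t)-m|\le5\}$$
is nonempty. Its *birth* is $b(h)=\min P(h)$. For $j<n$, its *parent* is $(j+1,m')$, where $m'$ is an integer nearest to $\tau_{j+1}(b(h))$.

The rates are positive, and $\lambda_j\ge\Lambda^\eta\lambda_{j+1}$. So $\tau_{j+1}$ varies by at most $10\Lambda^{-\eta}$ on $P(h)$, and $P(h)$ lies in the life of the parent.

**Lemma 5.2.** *Let $h$ have level $j$, life $P$ and birth $b$.*

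1. *If $I$ is present at level $j\ge1$ at time $b$, then $\lambda_{i,I}\ge e^{-10}\lambda_{i,I}(b)$ on $P$ for $1\le i\le j$. Hence $\lambda_j\ge e^{-10}\lambda_j(b)$ on $P$, and $|P|\le10e^{10}/\lambda_j(b)$.*
2. *If $j\ge1$ and $\nu_{j,I}\ge\Lambda^{2R}$ somewhere on $P$, then $I$ is present at level $j+1$ throughout $P$. Each $\lambda_{i,I}$ with $1\le i\le j+1$ varies on $P$ by a factor of at most $1+\varepsilon$.*
3. *If $j<n$, then $|\lambda_{j+1}(t)-\lambda_{j+1}(b)|\le C\varepsilon\lambda_j(t)$ for $t\in P$.*

*Proof.* We have $\int_P\lambda_j\le10$.

(1) Since $\lambda_j\ge1/s_I$, the function $s_I$ grows on $P$ by a factor of at most $e^{10}$. Each $\nu_{i,I}$ is nondecreasing.

(2) Let $t_1$ be such a time and $s=s_I(t_1)$. Then $a_I(t_1)\ge\Lambda^2\delta_j$. Within $s/2$ of $t_1$ we have $a_I\ge\delta_{j+1}$ and $\lambda_j\ge\Lambda^{2R}/(Cs)$. Thus $|P|\le C\Lambda^{-2R}s$, so $a_I$ and $s_I$ vary on $P$ by a factor of at most $1+C\Lambda^{-2R}$.

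(3) For $j=0$, use $\lambda_1\le1=\varepsilon\lambda_0$. For $j\geq 1$, take $t_1,t_2\in P$ and an event $I$ attaining $\lambda_{j+1}(t_1)$. If $(a_I/\delta_j)^R\le(s_I/\delta_j)^\eta$ at $t_1$, then
$$\lambda_{j+1}(t_1)=\varepsilon\lambda_{j,I}(t_1)\le\varepsilon\lambda_j(t_1).$$
Otherwise $\nu_{j,I}(t_1)\ge\sigma_0^{-\eta}\ge\Lambda^{2R}$, and (2) gives $\lambda_{j+1}(t_1)\le(1+\varepsilon)\lambda_{j+1}(t_2)$. In both cases
$$\lambda_{j+1}(t_1)-\lambda_{j+1}(t_2)\le\varepsilon\max\{\lambda_j(t_1),\lambda_j(t_2)\}.$$
Apply this to $b$ and $t$ in both orders, and use (1). ∎

For a record of level $j\ge1$, define its *index* by $\iota(h)=-\log_\Lambda(\delta_j\lambda_j(b(h)))$. We have $\delta_j\lambda_j\le\sigma_0^{1-\eta}$. By Lemma 5.2(1), the rate of a parent at its birth is at most that of its child at its birth. Therefore
$$\kappa\iota(h)>1,\qquad\iota(\text{parent of }h)\ge\iota(h)-1.\tag{5.1}$$

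### 5.2. Transmitting Information Between Levels

A record will hold only boundedly many bits. Longer messages are spread over its descendants.

**Definition 5.3.** Let $h$ have level $j\ge1$ and birth $b$. Its *word* $w(h)$ consists of the following items.

* The integer $\lfloor\iota(h)\rfloor$.
* The integers $\lfloor\log_\Lambda(\delta_i\lambda_i^h)\rfloor$ for $\max\{1,j-\lfloor\iota(h)\rfloor\}\le i\le j$. Here $\lambda_i^h$ is the maximum of $\lambda_{i,I}(b)$ over the events present at level $j$ at time $b$.
* A prediction. Let $L(h)$ be the least power of two that is at least $10e^{10}/\lambda_j(b)$, and put $I(h)=I(L(h),b)$. Let $i(h)$ be least with $2^{-i(h)}L(h)\le\delta_j\Lambda^{-\iota(h)}$. If $I(h)\in\mathcal D$, include $\log_2(L(h)/\delta_j)$, the integer $i(h)$, the residue of $t_{I(h)}/L(h)$ modulo 4, and the name of $c_{I(h),i(h)}$.

Consecutive integers in the second item differ by at most $R+1$, so $w(h)$ has $O(\iota(h))$ bits. For $t\in P(h)$, Lemma 5.2(1) gives
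$$L(h)\le t-t_{I(h)}<3L(h).\tag{5.2}$$

An *$i$-block* is a set of $2^i$ consecutive positive levels whose highest level is divisible by $2^i$. A record *carries channel $i$* if $2^{i-2}\le\kappa\iota(h)\le2^i$.

When a record at the top of an $i$-block carries channel $i$, cut its word into $2^i$ pieces of bounded length, one for each level of the block. Suppose a record $h$ in this block and all its ancestors in the block carry channel $i$. Then $h$ receives an *entry*: the appropriate piece of the top ancestor's word, and two marks saying whether $h$ is at the top or bottom of the block. The entry is kept in slot $i\bmod3$. A record carries at most one channel per slot.

Let $h'$ be the ancestor $k$ levels above $h$. We say that $w(h')$ is *delivered to $h$* if $k\le\iota(h')$ and, for some $i$, the record $h'$ is at the top of an $i$-block strictly above $h$ in which all ancestors of $h$ carry channel $i$.

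The entries of the ancestors of $h$ determine the words delivered to $h$ and their levels. Indeed, read upward in one slot from a bottom mark to the first top mark, and then test $k\le\lfloor\iota(h')\rfloor$.

**Lemma 5.4.** *Let $h$ have level $j\ge1$, and let $t\in P(h)$. Suppose that at time $t$ an event $I$ is present at level $j$, with $(a_I/\delta_j)^R\ge(s_I/\delta_j)^\eta$. Then some $w(h')$ is delivered to $h$, with $\nu_{l,I}(t)\ge\Lambda^{2R}$ for every level $l$ from that of $h$ to that of $h'$.*

*Proof.* Write $s_I(t)/\delta_j=\Lambda^u$, so that $\kappa u\ge2$. For $0\le k\le8\kappa u=\eta u/(2R)$, we have $a_I(t)/\delta_{j+k}\ge\Lambda^{\eta u/(2R)}$. Thus $j+k\le n$ and
$$\nu_{j+k,I}(t)\ge\Lambda^{\eta u/2}\ge\Lambda^{2R}.$$
Let $\iota_k$ be the index of the ancestor at level $j+k$. By Lemma 5.2(2), its rate at birth is at least $1/s_I(t)$, so $\iota_k\le u$.

Let $i\ge0$ be least such that $\kappa\iota_k\le2^i$ for all $k\le2^{i+2}$. The power of two in $[\kappa u,2\kappa u)$ qualifies, so $2^{i+2}\le8\kappa u$. By (5.1), $i\ge1$. Minimality gives $k_0\le2^{i+1}$ with $\kappa\iota_{k_0}>2^{i-1}$. By (5.1) again,
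$$\kappa\iota_k\ge2^{i-1}-\kappa2^{i+2}\ge2^{i-2}\qquad(2^{i+1}\le k\le2^{i+2}).$$
All these ancestors carry channel $i$, and their levels contain an $i$-block. At its top, $k\le2^{i+2}\le16\kappa\iota_k\le\iota_k$. ∎

**Lemma 5.5.** *Each record $h$ of level $j<n$ has an affine function $E_h$, known at its birth, such that on $P(h)$*
$$|E_h-\tau_{j+1}|\le C\varepsilon,\qquad|E_h'-\lambda_{j+1}|\le C\varepsilon\lambda_j .$$
*Up to an additive multiple of 10, it is determined by the words delivered to $h$ and $O(1)$ further bits.*

*Proof.* Let $b=b(h)$. If $\lambda_{j+1}(b)\le\varepsilon\lambda_j(b)$, choose slope zero. This always happens when $j=0$.

Otherwise, as in the proof of Lemma 5.2(3), an event $I$ attaining $\lambda_{j+1}(b)$ satisfies the hypothesis of Lemma 5.4 at time $b$. Let $h'$ be the lowest ancestor whose word is delivered to $h$. By Lemma 5.4, part (2) of Lemma 5.2 applies to $I$ and $h'$. Together with part (1), it gives
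$$\tfrac12\lambda_{j+1}(b)\le\lambda_{j+1}^{h'}\le e^{10}\lambda_{j+1}(b).$$
So $w(h')$ determines $\lambda_{j+1}(b)$ up to a bounded factor. With $O(1)$ further bits, specify a slope approximating it with relative error at most $\varepsilon$.

In either case, choose the intercept in $\varepsilon\mathbb Z$ so that $|E_h(b)-\tau_{j+1}(b)|\le\varepsilon$, and specify it modulo 10. Lemma 5.2 gives the slope estimate. Integrating over $P(h)$ gives the other estimate. ∎

### 5.3. Mapping Walks into a Jet Space

**Definition 5.6.** Each level $j$ has a tape, with letters $z_j(y)$ in cells $y\in\frac1{100}\mathbb Z$. We fill the tapes from the top level down. The record $h=(j,m)$ fills the 100 cells in $[m,m+1)$, as follows.

The first cell holds the *symbol* of $h$. It lists $m$ and the number of the parent modulo 10, the entries of $h$, and the further bits from Lemma 5.5. If $j<n$, the next cells hold copies of the at most 22 letters $z_{j+1}(y)$ with
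$$\big|\,|y-\tau_{j+1}(b(h))|-3\,\big|\le\tfrac1{20}.\tag{5.3}$$
The symbol also lists these positions $y$ modulo 10. The remaining cells are blank. The letters belong to an alphabet of bounded size. They are known at time $b(h)$, since the copied letters belong to records already born.

Fix smooth functions $\varphi,\chi:\mathbb R\to[0,1]$. The function $\varphi$ is supported in $[-1,1]$ and satisfies $\sum_m\varphi(\cdot-m)=1$. The function $\chi$ equals 1 on $[-3,3]$ and is supported in $[-3.01,3.01]$. Define smooth clocks by
$$\theta_0=\tau_0,\qquad\theta_{j+1}=\sum_m\varphi(\theta_j-m)E_{(j,m)} .$$
With orthonormal vectors $e(\cdot,\cdot)$, put
$$S_j(\theta)=\Big(e^{2\pi i\theta/10},\ \sum_y\chi(\theta-y)\,e(y\bmod10,\ z_j(y))\Big),$$
$$F_j=\delta_j^r\,S_j\circ\theta_j,\qquad F=\Big(\sum_{j\text{ even}}F_j,\ \sum_{j\text{ odd}}F_j\Big).$$

Induction and Lemma 5.5 give $|\theta_j-\tau_j|\le C\varepsilon$. Thus only living records contribute, and $F|_{[0,t]}$ is known at time $t$. The function $F$ takes values in a Euclidean space of bounded dimension. Bounds for $S_j$ and its derivatives do not depend on the size of the alphabet.

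**Lemma 5.7.** *Put $\beta_j=\sum_{i\le j}\Lambda^{i-j}\delta_i\lambda_i$, so that $\beta_j\lesssim1$. Then*
$$|\theta_j^{(k)}|\le(\beta_j/\delta_j)^k\quad(1\le k\le r+1),\qquad|F_j^{(k)}|\le C\delta_j^{r-k}\beta_j^k\quad(0\le k\le r+1),$$
*and $\int_0^T|F^{(r)}|^2\lesssim T$.*

*Proof.* Write $\mu_j=\beta_j/\delta_j$, so that $\mu_{j+1}=\lambda_{j+1}+\Lambda^{-2}\mu_j$. Near a given time, fix a contributing record $(j,m_0)$ and write
$$\theta_{j+1}=E_{(j,m_0)}+\sum_m\varphi(\theta_j-m)\big(E_{(j,m)}-E_{(j,m_0)}\big).\tag{5.4}$$
The differences in parentheses have size at most $C\varepsilon$ and slope at most $C\varepsilon\lambda_j$. By induction,
$$|\theta_{j+1}^{(k)}|\le\mathbf 1_{k=1}\lambda_{j+1}+C\varepsilon\mu_j^k\le\mu_{j+1}^k.$$
The chain rule gives the bounds for $F_j$.

For an event present at level $j$, we have $\delta_j\lambda_{j,I}\le(\delta_j/s_I)^{1-\eta}$. Sum over the levels with $\delta_j\le a_I$ and use Proposition 4.4(1). This gives
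$$\sum_j\int_0^T\beta_j^{2r}\lesssim T+\sum_I\int_{t_I}^\infty\Big(\frac{a_I}{s_I}\Big)^{2r(1-\eta)}\lesssim T+\sum_I\sigma_I^{2r(1-\eta)}|I|\lesssim T .$$
This bounds $\sum_j\int|F_j^{(r)}|^2$. For $i<j$, integration by parts gives
$$\Big|\int_0^T\langle F_j^{(r)},F_i^{(r)}\rangle\Big|\lesssim\delta_i+\Lambda^{i-j}\int_0^T\beta_j^{r+1}\beta_i^{r-1}\le\delta_i+\Lambda^{i-j}\int_0^T(\beta_j^{2r}+\beta_i^{2r}).$$
The sum over $i<j\le n$ is $O(T)$. ∎

Now consider a second walk $\tilde\gamma$, and mark its objects with tildes. The walks *agree at level $j$* at time $t$ if
$$|S_j(\theta_j(t))-\tilde S_j(\tilde\theta_j(t))|<1/100.$$
In that case, shift the second walk's clock and tape at this level by a multiple of 10, so that $|\theta_j(t)-\tilde\theta_j(t)|<0.02$. Cells with $|y-\theta_j(t)|\le2.98$ have weight 1 for both walks and therefore hold the same letters. In particular, the records with $|m-\theta_j(t)|\le3/2$ have identical cells.

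Suppose the walks agree at all levels from $j$ up. Each symbol identifies the parent, so these records also have identical chains of ancestral symbols. They therefore have the same delivered words. They also have the same affine functions: the functions differ by a multiple of 10, and both are close to $\theta_{j+1}$ at time $t$.

**Lemma 5.8.** *There is $K_0\ge1$, depending on the data but not on $A$, with the following property. Let $t\in[T/2,T]$, $j\ge1$ and $\delta_j\le\sigma_0^2T/4$. If the walks agree at all levels $\ge j$ at time $t$, and $d(\gamma(t),\tilde\gamma(t))\le A\delta_j$, then $d(\gamma(t),\tilde\gamma(t))\le K_0\delta_j$.*

*Proof.* Put $\delta=\delta_j$, and let $h$ be a common record of level $j$ as above. First consider $\gamma$ alone. Let $L$ be the least power of two in $[\sigma_0^{-2}\delta,T/4]$ with
$$\rho_{I(L,t)}>\delta(\delta/L)^{\eta/2},$$
and put $I=I(L,t)$. If there is none, put $L=T/4$ and $I=[-T,0)$. By minimality and Proposition 4.4(1),
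$$\sum_{L'<L}\rho_{I(L',t)}\lesssim\delta.\tag{5.5}$$

In both cases $s_I(t)\le8L$. Also $a_I(t)\ge\delta(L/\delta)^{\eta/2}$, because $(1+\eta/2)(1-\eta)\le1-\eta/2$ and $\sigma_0L\ge\delta(L/\delta)^{1/2}$. So Lemma 5.4 delivers a word $w(h')$ to $h$.

By Lemma 5.2(2), the rate of $h'$ at its birth is at least $\Lambda^{2R}/(16L)$. Hence $\delta\le L(h')\le L/4$, and $I(h')\in\mathcal D$ by (5.2). The definition of delivery gives $2^{-i(h')}L(h')\le\delta$.

Do the same for $\tilde\gamma$. Each of the two words obtained is delivered for both walks. Choose the one with smaller $L(h')$. By (5.2), it specifies the same interval, precision and name for both walks. By Proposition 4.4(3), it specifies the same prediction. By Proposition 4.4(2) and (5.5), this prediction is within $O(\delta)$ of both walks at time $t$. ∎

**Lemma 5.9.** *If $l$ is the highest level at which the walks disagree at time $t$, then $\delta_l\lesssim d(jF(t),j\tilde F(s))$ for all $s\in[0,T]$.*

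*Proof.* Choose $\delta$ comparable to $\delta_l$ and small enough that $\delta\beta_j/\delta_j\le1$ for both walks and all $j>l$. Put
$$\Delta_j=\max_{0\le k<r}\delta^k|(\theta_j-\tilde\theta_j)^{(k)}(t)|.$$
Then $\Delta_{l+1}\le2$. For $l<j<n$, both walks use the same affine functions in (5.4). Subtracting the two formulas gives
$$\Delta_{j+1}\le C\varepsilon\Delta_j\le\Lambda^{-2r-2}\Delta_j.$$

For $j\ge l+2$, the functions $S_j$ and $\tilde S_j$ coincide within $0.025$ of $\theta_j(t)$. Indeed, we only need to check cells with $2.98<|y-\theta_j(t)|\le3.035$. Take a common record $h$ of level $j-1$. Since $|\theta_j(t)-\tau_j(b(h))|\le0.01$, these cells satisfy (5.3). Their letters are therefore copied in $h$ for both walks.

It follows that, for $k<r$,
$$\sum_{j\ge l+2}\delta^k|(F_j-\tilde F_j)^{(k)}(t)|\le C\sum_{j\ge l+2}\delta_j^r\Delta_j\le C\Lambda^{-2}\delta_l^r .$$
Level $l+1$ lies in the other component of $F$ from level $l$. The levels below $l$ contribute at most $C\Lambda^{-r}\delta_l^r$ to $F-\tilde F$. Using Lemma 5.7 for the derivatives of the levels $\le l+1$, we obtain
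$$|F(t)-\tilde F(t)|\ge\delta_l^r/200,\qquad|F^{(r-1)}(t)-\tilde F^{(r-1)}(t)|\lesssim\delta_l.\tag{5.6}$$

Let $\varrho=d(jF(t),j\tilde F(s))$ and $U=\tilde F^{(r-1)}$. Lemma 3.1 and (5.6) give $|U(t)-U(s)|\lesssim\delta_l+\varrho$. By Lemma 5.7, between $s$ and $t$ the function $U$ differs from its linear interpolant by
$$\lesssim\sum_j\min\{\delta_j,|t-s|^2/\delta_j\}\lesssim\varrho.$$
So its oscillation there is $O(\delta_l+\varrho)$. Taylor's formula, Lemma 3.1 and (5.6) now give $\delta_l^r\lesssim\varrho^{r-1}(\delta_l+\varrho)$. Since $r\ge2$, the claim follows. ∎

**Proposition 5.10.** *There are $N$ and $K\ge1$, depending only on the data, with the following property. Put $H=J^{r-1}(\mathbb R,\mathbb R^N)\times\mathbb R^N$. For each power of two $T$ and each walk $\gamma$, there is a curve $\Phi_\gamma:[0,T]\to H$ such that:*

1. *$\Phi_\gamma|_{[0,t]}$ is known at time $t$.*
2. *$\Phi_\gamma$ has length at most $KT$ and stays within $KT$ of the identity.*
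3. *Whenever $d(\gamma(t),\tilde\gamma(s))\le1000T$,*
$$|t-s|+d(\gamma(t),\tilde\gamma(s))\le K\,d(\Phi_\gamma(t),\Phi_{\tilde\gamma}(s))+K .$$

*Proof.* For bounded $T$, constant curves suffice. It is also enough to prove (3) for $s,t\ge T/2$. We can then double $T$, precede the walk by a stationary period, and keep the second half of the curve.

Let the first component of $\Phi_\gamma$ be $jF$, constructed with $A=2K_0\Lambda$. Lemma 5.7 and homogeneity give (2) for this component.

Put $D=d(\gamma(t),\tilde\gamma(t))$ and $c_0=\sigma_0^2/4$. If $A\le D\le c_0T$, choose $j\ge1$ with $2K_0\delta_j\le D<A\delta_j$. By Lemma 5.8, the walks disagree at some level $\ge j$. Lemma 5.9 gives $D\lesssim d(jF(t),j\tilde F(s))$.

For larger $D$ we use one scale of Assouad's construction. Color a maximal $c_0T/10$-separated set with boundedly many colors, so that points of the same color are more than $2000T$ apart. Let the coordinates of $\psi(w)$ be the distances from $w$ to the color classes, truncated at $T$. Then $|\psi(w)-\psi(w')|\gtrsim T$ when $c_0T\le d(w,w')\le1002T$.

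Let the second component of $\Phi_\gamma$ be the piecewise linear curve equal to $\psi(\gamma(t-1))$ at integers $t$. Since $|t-s|\le d(jF(t),j\tilde F(s))$, the two components together give (3). ∎

## 6. Lifting Walks with Bounded Speed

In this section we combine the curves of Proposition 5.10 into a single Lipschitz path and prove the main theorem.

### 6.1. Scheduling the Lifts

Put $K_1=20K$, $c=1/(30K_1^3)$ and $V=5000K_1$. Choose integers $k$ and $M$ with
$$Q:=2^k\ge1000K_1,\qquad M\ge30000+\log_2(1/c).$$
A *color* consists of a *label* in $\{0,\dots,4M\}$, a residue modulo $k$, and a residue modulo 4. Let $G$ be the product of one copy of $H\times\mathbb R^2$ for each color. Fix a power of two $T_0\ge\operatorname{diam}W$.

For a dyadic interval $I$, let $I^{--},I^-,I^+$ be its translates by $-2|I|,-|I|,|I|$. Its *window* is $3I=I^-\cup I\cup I^+$.

**Definition 6.1.** Given a walk $\gamma$, we move a point of $G$ in integer steps, starting from the identity at time $-T_0$. Its position after step $t$ is $\Psi_\gamma(t)$. The moves are made by *jobs*, which are certain dyadic intervals in $[0,\infty)$ of length at most $T_0$.

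*Creation.* Whether $I$ is a job is decided at the beginning of its window, with longer intervals treated first. All intervals of length $T_0$ are jobs. For a shorter $I$, let $J$ be the shortest job strictly containing it. Then $I$ is a job exactly when $J$ was delayed, as defined below, at every step in $I^{--}$.

*Color.* The residues of a job $I$ are those of $\log_2|I|$ modulo $k$ and $t_I/|I|$ modulo 4. Its label avoids the labels of the following existing jobs, with ties broken by a fixed rule:

* (a) the $M$ shortest jobs that are longer than $I$ and whose windows contain $I^-$;
* (b) for each of $I^-,I,I^+$, the $M$ shortest jobs strictly containing it.

*Route.* A job $J$ of length $b$ follows a closed route in the factor of its color, based at the position where it first moves. Let $\Phi_\gamma^J$ be the curve of Proposition 5.10 on the closure of $J^-\cup J$. Fix once and for all a maximal $5Kb$-separated set in $H$, and let $z$ be its point nearest to the initial $H$-coordinate. The route has five stages.

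1. Move the planar coordinate straight to a nearest point $v\in b\mathbb Z^2$, and then to $v+(b/2,0)$.
2. Move the $H$-coordinate along a geodesic to the start of $z\Phi_\gamma^J$.
3. Move the planar coordinate straight to $v+(b/2,b/2)$.
4. Follow $z\Phi_\gamma^J$.
5. Reverse stage 3, return the $H$-coordinate along a geodesic to its initial value, and reverse stage 1.

The route has length at most $K_1b$. Its increments are applied by right multiplication. At a step $t\in J^-\cup J$, the job's *target* is the point of stage 4 with parameter $t$. At a step in $J^+$, its target is the end of the route.

*Steps.* A job moves only during its window. It is *blocked* during the window of any shorter job of the same color. Each step has a total budget of length $V$. The unblocked jobs, shortest first, advance along their routes until they reach their targets or the budget runs out. A job $J$ is *delayed* if it is blocked, or if the jobs of length at most $|J|$ use the entire budget.

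Thus $\Psi_\gamma(t)$ is known at time $t$, and $\Psi_\gamma$ is $V$-Lipschitz. A job that is not delayed reaches its target.

**Lemma 6.2.** *Each job $J$ is delayed at no more than $|J|/100$ steps of its window. The jobs contained in $J$ have total length at most $2|J|$.*

*Proof.* We induct on $b=|J|$. By the inductive hypothesis, each dyadic interval of length $b$ contains jobs of total length at most $3b$. Let $\mathcal J$ be the set of jobs of length at most $b$ whose windows meet $3J$. They lie in the concentric interval $5J$, so their total length is at most $15b$. They can use the entire budget at no more than $15K_1b/V$ steps.

Now let $J'$ be a job that blocks $J$. Then $|J'|\le b/Q$. If its window begins before that of $J$, it can block only within the first $3b/Q$ steps.

Otherwise, rule (a) gives $M$ jobs $J''\in\mathcal J$ that are longer than $J'$ and whose windows contain $J'^-$. For each of them, $3J'\subseteq5J''$. Since $\sum_{J''\in\mathcal J}|5J''|\le75b$, such jobs $J'$ block at most $75b/M$ steps. Altogether, $J$ is delayed at no more than
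$$(15K_1/V+3/Q+75/M)\,b\le b/100$$
steps.

If $I$ is a maximal job strictly inside $J$, then $J$ is delayed for at least a third of $I^{--}\cup I^-\cup I$. From these intervals, choose a subfamily with the same union and overlap at most two. It follows that the maximal jobs have total length at most $6b/100$. The inductive hypothesis gives the second claim. ∎

Every job $J$ has an undelayed step in $J^-$ and another in $J^+$. So it is in stage 4 throughout $J$, and it finishes within its window.

The jobs of one color that have started but not finished therefore form a *stack*. Their lengths decrease by factors of at least $Q$, and each route is based at the current point of the preceding route. Jobs of length at most $b$ in a stack cause a total displacement of at most $2K_1b$.

Call $(b\mathbb Z\times\mathbb R)\cup(\mathbb R\times b\mathbb Z)$ the *$b$-grid*. By induction along the stack, a job of length $b$ starts on the $b$-grid and stays on the $b/2$-grid.

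### 6.2. Recovering the Walk

**Lemma 6.3.** *For all walks $\gamma,\tilde\gamma$ and integers $t\ge0$,*
$$d(\gamma(t),\tilde\gamma(t))\lesssim d(\Psi_\gamma(t),\Psi_{\tilde\gamma}(t))+1 .$$

*Proof.* Assume $D=d(\gamma(t),\tilde\gamma(t))\ge200K$. Choose a dyadic $I\ni t$ with $D/200<|I|\le D/100$. Suppose for a contradiction that $d(\Psi_\gamma(t),\Psi_{\tilde\gamma}(t))\le c|I|$.

For $\gamma$, let $J$ be the shortest job containing $I$, and put $b=|J|$. We work in the factor of its color. The current point on its route is $(z\Phi_\gamma^J(t_1),y_0)$, where $y_0$ is the center of a square of the $b$-grid. Either $I=J$, or $J$ had an undelayed step in $I^{--}$. In both cases $|t-t_1|\le3|I|$.

No job $J'$ in this stack has $c|I|\le|J'|<b$. To see this, let $I'\subseteq3J'$ be the dyadic interval of length $|J'|$ containing $t$. The job $J$ was created before $J'$. Every job strictly between $I'$ and $J$ lies strictly inside $I$, so there are at most $\log_2(1/c)<M$ of them. Rule (b) would therefore give $J'$ a different label from $J$.

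Consequently, the position for $\tilde\gamma$ in this factor is within
$$\zeta=3K_1c|I|$$
of $(z\Phi_\gamma^J(t_1),y_0)$.

Remove the jobs shorter than $b$ from the stack for $\tilde\gamma$. The resulting planar position is within $\zeta+2K_1b/Q<b/10$ of $y_0$, so it is off the $b$-grid. The last remaining job therefore has length $b$, and it is in stage 3, stage 4, or the reversal of stage 3. Its window contains $t$, so the residue modulo 4 shows that it is the same interval $J$. Its $H$-coordinate has the form $\tilde z\Phi_{\tilde\gamma}^J(t_2)$.

Suppose a removed job of length $b'$ displaces the $H$-coordinate. Then its first planar coordinate is congruent to $b'/2$ modulo $b'$. The still shorter jobs change this coordinate by less than $b'/4$, while $y_0\in b'\mathbb Z^2$. Hence $b'\le4\zeta$. The removed jobs thus displace the $H$-coordinate by at most $8K_1\zeta$ in total, and
$$d\big(z\Phi_\gamma^J(t_1),\tilde z\Phi_{\tilde\gamma}^J(t_2)\big)\le9K_1\zeta<|I|/K .$$

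Both curves $\Phi^J$ stay within $2Kb$ of the identity. So $d(z,\tilde z)<5Kb$, which forces $z=\tilde z$. Also $d(\gamma(t_1),\tilde\gamma(t_2))\le D+6b\le206b$. Proposition 5.10(3) now gives
$$|t_1-t_2|+d(\gamma(t_1),\tilde\gamma(t_2))\le|I|+K .$$
Therefore $D\le7|I|+K+2<D$, a contradiction. ∎

**Theorem 6.4.** *Let $p\ge2$, and let $X$ be a doubling metric space that is a Lipschitz subquotient of a Markov $p$-convex geodesic space $Y$. For each integer $r$ with $2r>p+1$, there is $m$ such that $X$ is a Lipschitz subquotient of $J^{r-1}(\mathbb R)^m$.*

*Proof.* First let $X$ be finite. Rescale it so that its nonzero distances are large in terms of the data, and take $W\supseteq X$ from Lemma 3.2. Define
$$Z=\{(t,\Psi_\gamma(t)):\gamma\text{ a walk},\ t\in\mathbb Z_{\ge0},\ \gamma(t)\in X\}\subseteq\mathbb R\times G,\qquad f(t,\Psi_\gamma(t))=\gamma(t).$$
Lemma 6.3 and the Lipschitz bound for $\Psi_{\tilde\gamma}$ give
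$$d(\gamma(t),\tilde\gamma(s))\lesssim|t-s|+d(\Psi_\gamma(t),\Psi_{\tilde\gamma}(s))+1 .$$
For distinct points of $X$, the last term is absorbed by the left side. So $f$ is well defined and Lipschitz.

Given $z=(t,\Psi_\gamma(t))\in Z$ and $x\in X$, replace the future of $\gamma$ by a shortest path to $x$. This does not change $\Psi_\gamma(t)$, and it produces a point of $f^{-1}(x)$ within $(V+1)d_W(f(z),x)$ of $z$. Thus $f$ is a Lipschitz quotient map. Its constant and the group $\mathbb R\times G$ depend only on the data.

For general $X$, choose increasing finite subsets $X_i$ with dense union, all containing a point $x_0$. Their data are uniformly bounded. After dilating and translating, we have 1-Lipschitz quotient maps $f_i:Z_i\to X_i$ with a common constant, each sending the identity to $x_0$.

The completion $\bar X$ is proper, since it is doubling. So a subsequence of the graphs of the $f_i$ converges, in the Kuratowski sense, in $(\mathbb R\times G)\times\bar X$. The limit is the graph of a 1-Lipschitz map $f:Z\to\bar X$.

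If $z_i\to z$ and $x_i\to x$ with $z_i\in Z_i$ and $x_i\in X_i$, then the lifts of $x_i$ near $z_i$ form a bounded sequence. Any limit point is the required lift of $x$ near $z$. Hence $f$ is a Lipschitz quotient map onto $\bar X$, and its restriction to $f^{-1}(X)$ is one onto $X$.

Finally, $\mathbb R\times G$ is a graded subgroup of $J^{r-1}(\mathbb R)^m$ for some $m$ depending only on the data. ∎
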